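# Autoequivalences supported on flopping curves

Claude

*Autonomous unpublished manuscript*

**Abstract.** For a flopping contraction of a quasi-projective threefold $X$ with Gorenstein terminal singularities, Namanya constructed an action on $D^b(\operatorname{coh}X)$ of the fundamental group of the complement of an infinite hyperplane arrangement. We prove that this action is faithful. Its image consists of all Fourier–Mukai autoequivalences that are the identity away from the flopping curves. We also prove that the arrangement complement is aspherical, that the Hirano–Wemyss stability manifold is contractible, and that complete locally every tilting complex is obtained, up to shift, by iterated mutation.

## 1. Introduction

We work over $\mathbb C$. Let $h\colon X\to X_{\rm con}$ be a flopping contraction of quasi-projective threefolds, where $X$ has Gorenstein terminal singularities. Let $p_1,\dots,p_t$ be the points over which $h$ is not an isomorphism. The formal fibre over $p_k$ has $n_k$ curves and determines an infinite arrangement $\mathcal H_k^{\rm aff}$ in $\mathbb R^{n_k}$ [IW2]. Building on [DW] and [IW2], Namanya [N, Theorem 1.2] constructed a homomorphism
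$$m^{\rm aff}\colon\ \prod_{k=1}^t\pi_1\big(\mathbb C^{n_k}\setminus(\mathcal H_k^{\rm aff})_{\mathbb C}\big)\longrightarrow \operatorname{Auteq}D^b(\operatorname{coh}X).$$

### Previous results

- For the *finite* subarrangement, the complete local action is faithful [HW1, AW]. All bounded t-structures on the corresponding null category come from mutation [HaW1].
- For the infinite arrangement, Hara and Hirano [HH, §4] record faithfulness as an expectation. They report it as known only for $cA_n$ singularities under an extra hypothesis, by work of Ishii–Ueda–Uehara [IUU] and Toda.
- Shimpi [Sh] classified the t-structures within one tilt of the perverse heart. Results for a single curve are surveyed in [HaW2].
- Hirano and Wemyss [HW2] showed that a component $\operatorname{Stab}^\circ_n\mathcal D$ of the space of normalised stability conditions is the regular covering of the arrangement complement determined by the mutation action. They described the Fourier–Mukai autoequivalences that are linear over the base and are assumed to preserve this component.
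- Asphericity is known for affine Coxeter arrangements [PS], and the $K(\pi,1)$ conjecture for all Artin groups is proved in [O]. The arrangement $\mathcal H^{\rm aff}$ is usually not a Coxeter arrangement.

### New results

Let $j\colon X^\circ\to X$ be the complement of the flopping curves. A functor is *Fourier–Mukai* if it has a kernel in $D^-(\operatorname{coh}X\times X)$ whose support is proper over both factors.

**Theorem A.** *The homomorphism $m^{\rm aff}$ is injective. Its image consists of exactly the Fourier–Mukai autoequivalences $\Phi$ with $j^*\circ\Phi\cong j^*$.*

There is no restriction on the Dynkin type or on the number of curves, and $X$ need not be smooth or $\mathbb Q$-factorial.

Theorem A follows from a local statement. Let $\mathfrak X\to\operatorname{Spec}R$ be a formal fibre with $n\geq1$ curves, and let $\Lambda$ be the basic algebra derived equivalent to $\mathfrak X$ by [VdB]. Let $\mathcal D\subset D^b(\operatorname{mod}\Lambda)$ consist of the complexes with finite length cohomology. A perfect complex $E$ is *presilting* if $\operatorname{Hom}(E,E[i])=0$ for all $i>0$. A tilting complex is *reachable* if it is obtained from $\Lambda$ by left and right mutations at indecomposable summands.

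**Theorem B.**

1. *Up to shift, every presilting complex over $\Lambda$ lies in $\operatorname{add}T$ for a reachable tilting complex $T$.*
2. *The group $\pi_1(\mathbb C^n\setminus\mathcal H^{\rm aff}_{\mathbb C})$ acts freely on the orbit of $\Lambda$. In particular it acts faithfully on $\mathcal D$.*
3. *The space $\mathbb C^n\setminus\mathcal H^{\rm aff}_{\mathbb C}$ is aspherical, and $\operatorname{Stab}_n^\circ\mathcal D$ is its contractible universal cover.*

### Method

We first show that finite length top cohomology of a presilting complex can always be removed by mutation (§4). We then use the size of this cohomology as a Morse function, in the style of [BB], on the simplicial complex of tilting complexes (§5).

Heights built from cohomology and controlled by a Cartan form are inspired by [O]. Shortening a complex by tilting at a torsion pair follows [AM, HaW1]. Lemma 3.4 draws on the geometric hearts of [Sh] and the ample bimodules of [Mi]. No result of these five papers is used in the proofs.

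## 2. Mutation and alcoves

Until §6 we work complete locally. The ring $R$ is an isolated cDV singularity with punctured spectrum $U$. We have $\Lambda=\operatorname{End}_R(N)$, where $N$ is reflexive with $n+1$ indecomposable summands.

The Euler form makes $K_0(\operatorname{per}\Lambda)_{\mathbb R}$ dual to $K_0(\mathcal D)_{\mathbb R}$. We write the pairing as $\theta(A)$. Let $\delta$ be the class of a closed point of $\mathfrak X$, and put
$$\operatorname{rk}P=[P](\delta),\qquad \mathbb E=\{\theta:\theta(\delta)=1\},\qquad \mathbb E_0=\{\theta:\theta(\delta)=0\}.$$
With a suitable origin in $\mathbb E$, the arrangement $\mathcal H^{\rm aff}$ consists of the *walls* $\{\alpha=k\}$ for $k\in\mathbb Z$. Here $\alpha$ runs over the *restricted roots*, a finite spanning set of rational linear forms on $\mathbb E_0$. The chambers, called *alcoves*, are open simplices.

We use the following facts from [IW2] and [HW2, §§2–4 and §7].

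**(F1)** The iterated mutations of $N$ are in bijection with the alcoves, $C\mapsto N_C$, with $N=N_{C_0}$. Mutation is an involution and corresponds to crossing a wall. Each $N_C$ is basic and reflexive, and $\Lambda_C=\operatorname{End}_R(N_C)$ is maximal Cohen–Macaulay over $R$.

**(F2)** The bimodule $\operatorname{Hom}_R(N_C,N_{C'})$ is tilting of projective dimension at most one. For adjacent alcoves it defines the *mutation functor*. In general it is the derived tensor product of the bimodules along any minimal gallery from $C$ to $C'$. This defines the action of the fundamental groupoid of $\mathbb C^n\setminus\mathcal H^{\rm aff}_{\mathbb C}$. Loops act trivially on $K_0$, and the classes of the summands of $\Lambda_C$ span the cone over $\overline C$.

**(F3)** For every $\xi$ in a full rational lattice of $\mathbb E_0$ there is $I\in\operatorname{Pic}\mathfrak X\subset\operatorname{Cl}R$ such that $N_{C+\xi}\cong(N_C\otimes I)^{**}$ for all $C$.

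Thus a reachable $T$ has an alcove $C(T)$, and $\operatorname{End}T\cong\Lambda_{C(T)}$. Over $U$ it agrees, summand by summand, with $\operatorname{Hom}_R(N,N_{C(T)})$. From now on the letter $T$, with any decoration, denotes a reachable tilting complex.

Write $H^i_T(E)=\operatorname{Hom}(T,E[i])$. The support in $U$ of this module does not depend on $T$. Let $\mathcal A_T\subset\mathcal D$ be the heart of finite length $\operatorname{End}T$-modules. Its simple objects $S$ correspond to the summands of $T$, and the hyperplanes $\theta(S)=0$ bound $C(T)$. We write $\mu_ST$ for the left mutation at the summand corresponding to $S$.

As in [AI], write $E\ge E'$ if $\operatorname{Hom}(E,E'[i])=0$ for all $i>0$. This is a partial order on basic tilting complexes, and it is transitive whenever the middle term is tilting. For perfect $E$, its minimal complex over $\operatorname{End}T$ shows that
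$$T\ge E\iff\operatorname{Hom}(E,\mathcal A_T[<0])=0,\qquad E\ge T[r]\iff \operatorname{Hom}(E,\mathcal A_T[>r])=0.\tag{2.1}$$
In particular, $T\ge E\ge T$ implies $E\in\operatorname{add}T$, and $\mathcal A_T$ determines $T$.

**Left mutations.** Let $T_C^-\le T$ be obtained by left mutations along a minimal gallery from $C(T)$ to $C$. By (F2) and classical tilting theory, there is a torsion pair $(\mathcal T_C,\mathcal F_C)$ in $\mathcal A_T$ such that $(\mathcal F_C[1],\mathcal T_C)$ is a torsion pair in $\mathcal A_{T_C^-}$.

Any $\theta\in C$ is positive on the nonzero objects of the latter heart. So $A\in\mathcal T_C$ if and only if $\theta>0$ on all nonzero quotients of $A$. Likewise $A\in\mathcal F_C$ if and only if $\theta<0$ on all nonzero submodules of $A$. The class $\mathcal F_C$ is the extension closure of the simple objects at which one mutates along the gallery.

If $T\ge E$ with $E$ perfect, then (2.1) gives
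$$T_C^-\ge E\iff \operatorname{Hom}(E,\mathcal F_C)=0.\tag{2.2}$$
Call a simple $S\in\mathcal A_T$ a *descent* of $T$, relative to $E$, if $\operatorname{Hom}(E,S)=0$. Equivalently, $\mu_ST\ge E$. Any $T_C^-\ge E$ is obtained from $T$ by a sequence of mutations at descents.

**Right mutations.** Define $T_C^+\ge T$ in the same way using right mutations. Then $T=(T_C^+)^-_{C(T)}$, and $T_C^+$ is a complex of projective $\operatorname{End}T$-modules in degrees $0$ and $1$.

Let $P\in\operatorname{add}T_C^+$. The functor $\operatorname{Hom}(P,-)$ is right exact on $\operatorname{End}T$-modules, and $\operatorname{Hom}(P,E)=\operatorname{Hom}(P,H^0_TE)$ whenever $T\ge E$. For $A\in\mathcal A_T$ we have
$$\dim\operatorname{Hom}(P,A)=\max\{[P](L): L\text{ a quotient of }A\}.\tag{2.3}$$
Indeed, $[P](L)\le\dim\operatorname{Hom}(P,L)\le\dim\operatorname{Hom}(P,A)$. Equality holds, for all such $P$ at once, when $L$ is the largest quotient of $A$ lying in $\mathcal A_{T_C^+}$. We obtain:

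**(2.4)** *Suppose $T\ge E$ and $H^0_TE$ has finite length. If some $\theta\in C$ is $\le0$ on all quotients of $H^0_TE$, then $T_C^+\ge E[-1]$.*

## 3. Semistable modules

Let $\zeta\in K_0(\operatorname{per}\Lambda)_{\mathbb R}$. An object $A\in\mathcal A_T$ is *$\zeta$-semistable* if $\zeta(A)=0$ and $\zeta\ge0$ on all quotients of $A$. These objects form an extension-closed abelian subcategory $\mathcal W_T(\zeta)$. Its simple objects are called *$\zeta$-stable*.

Fix a general element $g$ of the maximal ideal of $R$, so that $R/g$ is a Kleinian singularity. Stable modules have only scalar endomorphisms, so they are killed by $g$.

**Lemma 3.1.** *For each $T$ there is a positive semidefinite symmetric form $(\ ,\ )_T$ on $K_0(\mathcal D)_{\mathbb R}$, with radical $\mathbb R\delta$, with the following property. If $A,A'\in\mathcal A_T$ are killed by $g$ and $\operatorname{Hom}(A,A')=\operatorname{Hom}(A',A)=0$, then $(A,A')_T\le0$. The inequality is strict if $\operatorname{Ext}^1(A,A')\ne0$.*

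*Proof.* Put $B=\operatorname{End}T$ and $\bar N=(N_{C(T)}/g)^{**}$, with duals taken over $R/g$. The map $B/g\to\operatorname{End}_{R/g}(\bar N)$ is a map of reflexive $R/g$-modules and is an isomorphism off the closed point. Hence it is an isomorphism.

By the McKay correspondence, $B/g=e\Pi e$, where $\Pi$ is a completed preprojective algebra of affine ADE type and $e$ is the sum of the vertex idempotents outside a proper subset $J$. On finite length $\Pi$-modules the Cartan form is
$$\chi(V,V')=\dim\operatorname{Hom}(V,V')+\dim\operatorname{Hom}(V',V)-\dim\operatorname{Ext}^1(V,V')$$
by [CB, Lemma 1]. It is positive semidefinite, and its radical is spanned by the vector of ranks of the indecomposable reflexive $R/g$-modules.

The space $K_0(\mathcal A_T)_{\mathbb R}$ is the quotient of the root space by $\mathbb R^J$. Identify it with $(\mathbb R^J)^\perp$, and let $(\ ,\ )_T$ be the restriction of $\chi$. Its radical is $\mathbb R\delta$.

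Let $\tilde A$ be the intermediate extension of $A$ to $\Pi$. Thus $\tilde Ae=A$, and $\tilde A$ has no nonzero submodule or quotient supported on $J$. The functor $A\mapsto\tilde A$ is fully faithful. For $i\in J$ let $\Sigma_i$ be the simple $\Pi$-module at $i$, and put $a_i=\dim\operatorname{Ext}^1(\tilde A,\Sigma_i)$. Define $a'$ similarly. If $\mathsf C_J$ is the Cartan matrix of $J$, then
$$(A,A')_T=-\dim\operatorname{Ext}^1_\Pi(\tilde A,\tilde A')-a^{\mathsf t}\,\mathsf C_J^{-1}a'.$$
The entries of $\mathsf C_J^{-1}$ are nonnegative, and are positive within each connected component of $J$. So $(A,A')_T\le0$.

Suppose equality holds. Then we can write $J=J_1\sqcup J_2$ so that there is no $\operatorname{Ext}^1$, in either direction, between the families $\{\tilde A\}\cup\{\Sigma_i\}_{i\in J_1}$ and $\{\tilde A'\}\cup\{\Sigma_i\}_{i\in J_2}$. An extension of $A$ by $A'$ is killed by $g$, because $\operatorname{Hom}(A,A')=0$. Its intermediate extension is filtered by the two families, so it is a direct sum of two modules, one filtered by each family. Hence the extension splits. ∎

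**Corollary 3.2.** *If $\zeta(\delta)\ne0$, the classes of distinct $\zeta$-stable objects of $\mathcal A_T$ are linearly independent.*

*Proof.* Write a relation as $v=\sum a_i[S_i]=\sum b_l[S_l]$, with disjoint index sets and nonnegative coefficients. Then $(v,v)_T\le0$, so $v\in\mathbb R\delta$. Since $\zeta(v)=0$, we get $v=0$. Taking lengths shows that all coefficients vanish. ∎

**Lemma 3.3.** *Let $T'=T_C^-$, and suppose $\zeta\le0$ on $\mathcal F_C$. Put $\mathcal W=\mathcal W_T(\zeta)$ and $\mathcal W'=\mathcal W_{T'}(\zeta)$.*

*(a) Let $E\in D^b(\operatorname{mod}\Lambda)$ satisfy $T'\ge E$, with $H^0_TE$ of finite length. If $\zeta\ge0$ on all quotients of $H^0_TE$, the same holds for $H^0_{T'}E$.*

*(b) The pair $(\mathcal T_C\cap\mathcal W,\ \mathcal F_C\cap\mathcal W)$ is a torsion pair in $\mathcal W$, and $((\mathcal F_C\cap\mathcal W)[1],\ \mathcal T_C\cap\mathcal W)$ is a torsion pair in $\mathcal W'$.*

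*Proof.* (a) Let $L$ be a quotient of $H^0_{T'}E$. The fibre of $E\to L$ is $\le T'$, hence $\le T$. So $H^0_TL$ is a quotient of $H^0_TE$. Also $H^{-1}_TL\in\mathcal F_C$. Therefore $\zeta(L)\ge0$.

(b) For $W\in\mathcal W$, the quotient of $W$ in $\mathcal F_C$ has $\zeta=0$. So the torsion and torsion-free parts of $W$ both lie in $\mathcal W$. The same holds for $\mathcal W'$, since $\zeta\ge0$ on $\mathcal F_C[1]$. For $F\in\mathcal F_C$, the conditions $F\in\mathcal W$ and $F[1]\in\mathcal W'$ are both equivalent to $\zeta(F)=0$.

Now let $A\in\mathcal T_C$. If $A\in\mathcal W$, then $A\in\mathcal W'$ by (a). Conversely, suppose $A\in\mathcal W'$ and let $K\subset A$ in $\mathcal A_T$. The torsion part $K'$ of $K$ is a subobject of $A$ in $\mathcal A_{T'}$, so $\zeta(K)\le\zeta(K')\le0$. Hence $A\in\mathcal W$. ∎

A *block* of $\mathcal W_T(\xi)$ is the extension closure of a connected component of the $\operatorname{Ext}^1$-quiver of its simple objects.

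Suppose $\xi\ge0$ on all quotients of $M\in\mathcal A_T$. Then $M$ has a largest quotient $M^0$ with $\xi(M^0)=0$. It is semistable, and every map from $M$ to a semistable module factors through it.

**Lemma 3.4.** *Let $\xi\in\mathbb E_0$ be rational, let $E\le T$ be perfect, and put $M=H^0_TE$.*

*(a) Each block of $\mathcal W_T(\xi)$ has finitely many simple objects. There are no morphisms of any degree between different blocks.*

*(b) Suppose $E$ is presilting, $M$ has finite length, and $\xi\ge0$ on all quotients of $M$. Let $\mathcal V$ be a block in which $M^0$ has a nonzero component $M_{\mathcal V}$, and put*
$$r=r(\mathcal V)=\max\{i:\operatorname{Hom}(E,\mathcal V[i])\ne0\}.$$
*Then $\operatorname{Hom}(E,L[r])=0$ for every quotient $L$ of $M_{\mathcal V}$ in $\mathcal V$. In particular, $\mathcal V$ has at least two simple objects.*

*(c) If $M$ has positive rank over $R$, then $T_C^-\ge E$ for only finitely many alcoves $C$.*

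*Proof.* Put $B=\operatorname{End}T$. For $\xi=0$ set $Y=\operatorname{Spec}R$ and $\mathscr B=B$, and let $G$ be the identity. For $\xi\neq0$ we construct $Y$, $\mathscr B$ and $G$ as follows.

*Construction.* Rescale $\xi$ so that (F3) gives a module $I$. The algebra $\bigoplus_{m\geq0} I^{(m)}$ of reflexive powers is finitely generated, since $I$ becomes nef, hence semiample, after finitely many flops [KM, §6.4]. Its Proj is a normal scheme $Y$, projective over $R$ and isomorphic to $\operatorname{Spec}R$ over $U$. The closed fibre has dimension exactly one, because $I$ is not torsion. Rescaling again, we may assume that $I$ extends to a very ample $\mathcal O_Y(1)$.

Let $\mathscr B$ be the reflexive extension of $B|_U$ to $Y$. For $m\ge0$ put
$$B_m=H^0(Y,\mathscr B(m))=\operatorname{Hom}_R(N_{C(T)},N_{C(T)+m\xi}).$$
As a right module, $B_m$ is $T^-_{C(T)+m\xi}$. The alcoves $C(T)+m\xi$ lie along a minimal gallery. So by (F2), multiplication gives $B_m\otimes^{\mathbf L}_BB_l\cong B_{m+l}$. Sheafifying gives $B_m\otimes_B^{\mathbf L}\mathscr B\cong\mathscr B(m)$.

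The functor $G=-\otimes_B^{\mathbf L}\mathscr B\colon D(B)\to D(\operatorname{Qcoh}\mathscr B)$ has right adjoint $\mathbf R\Gamma$. By Serre vanishing, the unit is invertible on the compact generator $B_m$ for $m\gg0$. Hence $G$ is fully faithful. It intertwines the autoequivalence $-\otimes^{\mathbf L}_BB_1$ with the twist by $\mathcal O_Y(1)$. So its image contains all $\mathscr B(m)$ with $m\in\mathbb Z$, and $G$ is an equivalence.

For a finitely generated module $A$ put $A_Y=\mathcal H^0(GA)$. Since $Y$ has cohomological dimension one,
$$\operatorname{Ext}^1_B(B_m,A)=H^1(Y,A_Y(-m)).$$
If the support of $A_Y$ contains a curve of the closed fibre, then the right side is nonzero for $m\gg0$. This follows from Riemann–Roch on that curve and the right exactness of $H^1$. Therefore:

**(3.1)** *If $\operatorname{Ext}^1_B(B_m,A)=0$ for all $m\geq 0$, then $\operatorname{Supp}A_Y$ contains no curve of the closed fibre.*

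If $A$ has finite length, the hypothesis of (3.1) says that $A\in\mathcal T_{C(T)+m\xi}$ for all $m$. Equivalently, $\xi\ge0$ on all quotients of $A$. In that case $A_Y$ has finite length.

*Proof of (a).* We claim that $\mathbf R\Gamma$ identifies the finite length $\mathscr B$-modules with $\mathcal W=\mathcal W_T(\xi)$. This is clear for $\xi=0$, so let $\xi\ne0$. The functor $-\otimes^{\mathbf L}B_1$ acts on $K_0(\operatorname{per}B)$ by $\theta\mapsto\theta+\theta(\delta)\xi$.

Let $W=H^0(\mathscr G)$ with $\mathscr G$ of finite length. Then $\mathbf R\!\operatorname{Hom}(B_m,W)$ lies in degree zero and has dimension $\dim W$ for every $m$. Hence $\xi(W)=0$ and $W\in\mathcal W$.

Conversely, let $0\ne W\in\mathcal W$. The complex $W\otimes^{\mathbf L}B_m$ lies in degrees $-1$ and $0$. Its Euler characteristic is $\dim W$, because $\xi(W)=0$. So $W\otimes B_m\ne0$ for all $m$, and $W_Y\ne0$.

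If $W$ is stable, a simple quotient $\mathscr S$ of $W_Y$ gives an injection $W\to H^0(\mathscr S)$. Its cokernel $W'\in\mathcal W$ has $W'_Y=0$, so $W'=0$. Taking extension closures proves the claim.

For a closed point $y\in Y$, the completed stalk $\widehat{\mathscr B}_y$ is an order in a matrix algebra over the domain $\widehat{\mathcal O}_{Y,y}$. It is therefore a connected semiperfect ring. So the blocks are the categories of finite length $\widehat{\mathscr B}_y$-modules, and (a) follows.

*Proof of (b).* The sheaf $\mathcal H^0(GE)=M_Y$ has finite length, and by adjunction it corresponds to $M^0$. Let $y$ be the point corresponding to $\mathcal V$. The minimal projective complex $Q$ representing the completion of $GE$ at $y$ occupies degrees $-r,\dots,0$. We have $r\ge1$, because $H^0Q$ is nonzero of finite length and so is not projective. For degree reasons,
$$\operatorname{Hom}(Q,Q[r])=\operatorname{Hom}(Q,(H^0Q)[r])=\operatorname{Hom}(E,M_{\mathcal V}[r]).$$
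This finite-dimensional space is the completed stalk at $y$ of the coherent sheaf $\mathscr E=\mathcal Ext^r_{\mathscr B}(GE,GE)$. It is therefore a direct summand of $H^0(Y,\mathscr E)$.

Since $Y$ has cohomological dimension at most one, the local-to-global spectral sequence shows that $H^0(Y,\mathscr E)$ is a quotient of $\operatorname{Hom}(E,E[r])=0$. Thus $\operatorname{Hom}(E,M_{\mathcal V}[r])=0$. Finally, $\operatorname{Hom}(E,-[r])$ is right exact and nonzero on $\mathcal V$, which gives both assertions.

*Proof of (c).* Suppose there are infinitely many such alcoves. Choose a sequence $C_l$ of them tending to infinity in a limiting direction. Take a lattice vector $\xi\ne0$ on which every restricted root has the same sign ($+$, $-$ or $0$) as on that direction.

For fixed $m$ and large $l$, every wall separating $C(T)$ from $C(T)+m\xi$ also separates $C(T)$ from $C_l$. Hence $T^-_{C(T)+m\xi}\ge T^-_{C_l}\ge E$. So $\operatorname{Ext}^1(B_m,M)=0$ for all $m$. But $M_Y$ has full support, which contradicts (3.1). ∎

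## 4. Every presilting complex is reachable

**Proposition 4.1.** *Let $E\le T$ be presilting, with $H^0_TE$ of finite length. Then a finite sequence of mutations at descents leads to some $T'\ge E$ for which there is a $\theta\in\mathbb E$ that is negative on all nonzero quotients of $H^0_{T'}E$.*

*Proof.* Suppose not. Call a pair $(T',\xi)$ *good* if $T'$ is obtained from $T$ by mutations at descents, $\xi\in\mathbb E_0$ is rational, and $\xi\ge0$ on all quotients of $M=H^0_{T'}E$. The pair $(T,0)$ is good.

Every good pair has $M^0\ne0$. Otherwise $\theta-m\xi$ would satisfy the conclusion, for any $\theta\in\mathbb E$ and $m\gg0$.

Choose a good pair for which as few restricted roots as possible vanish on $\xi$. With this $\xi$ fixed, choose a good pair $(T',\xi)$ and a block $\mathcal V$ of $\mathcal W=\mathcal W_{T'}(\xi)$ with $M_{\mathcal V}\ne0$, so that $r=r(\mathcal V)$ is minimal. Rename $T'$ as $T$. We will produce a smaller value of $r$.

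**Step 1: finitely many regions.** Call a wall *parallel* if its restricted root vanishes on $\xi$. Call the components of the complement of the parallel walls *regions*. Let
$$\Omega=\{\theta\in\mathbb E:\theta(L)>0\text{ for all nonzero quotients }L\text{ of }M^0\text{ in }\mathcal W\}.$$
This is an open rational polyhedron containing $C(T)$.

Suppose a restricted root $\alpha$ with $\alpha(\xi)=0$ is unbounded on $\Omega$. Then $\Omega$ has a rational recession direction $\zeta$ with $\alpha(\zeta)\ne0$. For small rational $\varepsilon>0$ the pair $(T,\xi+\varepsilon\zeta)$ is good, and fewer roots vanish on $\xi+\varepsilon\zeta$. This is impossible. So only finitely many regions meet $\Omega$.

**Step 2: torsion pairs on $\mathcal W$.** For $\theta\in\mathbb E$, let $\mathcal T^\theta\subset\mathcal W$ consist of the objects with $\theta>0$ on all nonzero quotients in $\mathcal W$. Let $\mathcal F^\theta\subset\mathcal W$ consist of those with $\theta<0$ on all nonzero subobjects in $\mathcal W$.

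Let $\theta$ lie in a region. For large generic $m$, the point $\theta+m\xi$ lies in an alcove $C$. We claim that $\xi\le0$ on $\mathcal F_C$. This class is generated under extensions by objects $S$ whose hyperplanes are the walls separating $C(T)$ from $C$. If $\xi(S)>0$, then $\theta(S)<0$ and $m<-\theta(S)/\xi(S)$. Only finitely many walls separate $C(T)$ from $\theta$, so this fails for large $m$.

Now $\theta$ and $\theta+m\xi$ agree on $\mathcal W$. So Lemma 3.3 shows that
$$(\mathcal T^\theta,\mathcal F^\theta)=(\mathcal T_C\cap\mathcal W,\ \mathcal F_C\cap\mathcal W)$$
is a torsion pair in $\mathcal W$. The decomposition of any fixed object is locally constant in $\theta$. Hence this torsion pair depends only on the region of $\theta$.

By Step 1 we may choose $\theta\in\Omega$, lying in a region, with $\mathcal F^\theta$ maximal. Take $m$ large enough that also $M\in\mathcal T_C$, and put $T'=T_C^-$. By (2.2) and Lemma 3.3(a), the pair $(T',\xi)$ is good.

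The category $\mathcal W'=\mathcal W_{T'}(\xi)$ has the torsion pair $(\mathcal F^\theta[1],\mathcal T^\theta)$. It generates the same triangulated category as $\mathcal W$. By Lemma 3.4(a), the blocks of either category correspond to the indecomposable direct factors of this triangulated category. So the extension closure $\mathcal V'$ of $(\mathcal F^\theta\cap\mathcal V)[1]$ and $\mathcal T^\theta\cap\mathcal V$ is a block of $\mathcal W'$. It has the same Grothendieck group as $\mathcal V$, so it has at least two simple objects.

**Step 3: every nonzero object of $\mathcal T^\theta\cap\mathcal V$ receives a nonzero map from $M^0$.** Note that $M^0\in\mathcal T^\theta$. If the assertion fails, take a simple subobject in $\mathcal V'$ of a counterexample. This is a simple $S\in\mathcal V'$ with $S\in\mathcal T^\theta$ and $\operatorname{Hom}(M^0,S)=0$.

Put $\eta=(S,-)_{T'}\in\mathbb E_0$. By Lemma 3.1, $\eta\le0$ on all other simple objects of $\mathcal W'$. The inequality is strict for at least one of them, since $\mathcal V'$ is connected. So $[S]$ is not in the radical, and $\eta(S)>0$.

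Choose $\lambda>0$ so that $\theta_0=\theta-\lambda\eta$ vanishes on $S$. Then $\theta_0$ is positive on every other simple object of $\mathcal W'$. It is therefore positive on every object of $\mathcal W'$ that is not filtered by $S$ alone. This includes the nonzero quotients of $M^0$ in $\mathcal W$, and the nonzero objects of $\mathcal F^\theta[1]$. Hence $\theta_0\in\Omega$ and $\mathcal F^\theta\subset\mathcal F^{\theta_0}$.

Choose $\theta_1\in\Omega$ with $\theta_1(S)<0$, lying in a region whose closure contains $\theta_0$. An object of $\mathcal F^{\theta_0}$ lies in $\mathcal F^{\theta'}$ for all $\theta'$ near $\theta_0$, and hence lies in $\mathcal F^{\theta_1}$. So $\mathcal F^\theta\subset\mathcal F^{\theta_1}$. The inclusion is strict, because $S\in\mathcal T^\theta\setminus\mathcal T^{\theta_1}$. This contradicts the choice of $\theta$.

**Step 4.** By Step 3, every object of $\mathcal T^\theta\cap\mathcal V$ is filtered by quotients of $M_{\mathcal V}$ in $\mathcal V$. Lemma 3.4(b) and the definition of $r$ give $\operatorname{Hom}(E,\mathcal V'[i])=0$ for all $i\ge r$. Moreover $M_{\mathcal V}\in\mathcal V'$ receives a nonzero map from $E$, so $(H^0_{T'}E)_{\mathcal V'}\ne0$. Thus $r(\mathcal V')<r$, contradicting minimality. ∎

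**Lemma 4.2.** *Let $E$ be presilting with $T\ge E\ge T[r]$, where $r\ge1$. Suppose $M=H^0_TE$ has positive rank. Then some $T'=T_C^-$ satisfies $T'\ge E\ge T'[r-1]$.*

*Proof.* By Lemma 3.4(c), we may choose $T'=T_C^-\ge E$ with $C$ at maximal gallery distance from $C(T)$.

Suppose $0\ne A\in\mathcal T_C$ and $\operatorname{Hom}(E,A)=0$. A simple subobject $S$ of $A$ in $\mathcal A_{T'}$ is a descent of $T'$. It lies in $\mathcal T_C\subset\mathcal A_T$, so its wall does not separate $C(T)$ from $C$. Crossing that wall contradicts maximality.

So every object of $\mathcal T_C$ is filtered by quotients of $M$. The functor $\operatorname{Hom}(E,-[r])$ is right exact on $\operatorname{End}T$-modules, and $\operatorname{Hom}(E,M[r])=\operatorname{Hom}(E,E[r])=0$. Hence this functor vanishes on $\mathcal T_C$. It follows that $\operatorname{Hom}(E,\mathcal A_{T'}[i])=0$ for $i\ge r$. Now apply (2.1). ∎

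*Proof of Theorem B(1).* Let $E\ne0$ be presilting. Then $E|_U\ne0$. Otherwise Calabi–Yau duality [IW1, §2] would give $\operatorname{Hom}(E,E[3])\cong\operatorname{End}(E)^*\ne0$.

Over $U$, the algebra $\Lambda$ is Morita equivalent to $\mathcal O_U$. A presilting complex over a commutative local ring is a shifted free module, as its minimal complex shows. Since $U$ is connected, we may shift $E$ so that $E|_U$ is a nonzero vector bundle in degree zero. Then for every $T$, the module $H^i_TE$ has finite length for $i\ne0$ and positive rank for $i=0$.

Suppose $T\ge E[b]$ with $b\ge1$. Apply Proposition 4.1 to $E[b]$, and perturb the resulting $\theta$ into an alcove. By (2.4) we obtain some $T'\ge E[b-1]$. Repeating this, we find $T\ge E$. Lemma 4.2, applied repeatedly, then gives a $T$ with $T\ge E\ge T$. So $E\in\operatorname{add}T$. ∎

## 5. Contractibility

Let $\Delta$ be the simplicial complex whose maximal simplices are the reachable tilting complexes, viewed as sets of indecomposable summands. We identify a simplex with the direct sum of its vertices. The assignment $P\mapsto[P]/\operatorname{rk}P$ extends affinely to a map $p\colon\Delta\to\mathbb E$.

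For fixed $T$, the simplices $T_C^+$ form a subcomplex $\mathbb A_T$, called the *apartment* of $T$. Adjacent alcoves give complexes that differ by one mutation, so $p$ maps $\mathbb A_T$ isomorphically onto $\mathbb E$. Comparing minimal galleries gives:

**(5.1)** *The apartments $\mathbb A_T$ and $\mathbb A_{\mu_ST}$ agree over the half-space $\theta(S)\ge0$.*

For $b\ge0$, let $\Delta_b$ be the union of the simplices $T\ge\Lambda[b]$. It contains the apartments of these $T$, and $\Delta=\bigcup_b\Delta_b$. In this section $E=\Lambda[b]$, and descents are taken relative to $E$.

### 5.1. Ordering the apartments

Let $\sigma$ be a nonempty simplex of $\Delta_b$. When $b=0$ we also allow $\sigma=\emptyset$. Let $\mathcal S(\sigma)$ be the set of $T\ge E$ containing $\sigma$. A simple $S\in\mathcal A_T$ is *off $\sigma$* if $\operatorname{Hom}(\sigma,S)=0$, that is, if $\mu_ST$ still contains $\sigma$. Let $D(T)$ be the set of descents of $T$ that are off $\sigma$.

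**Lemma 5.1.** *(a) Each element of $\mathcal S(\sigma)$ has only finitely many elements of $\mathcal S(\sigma)$ below it. There is a least element $T_0$, and it is the only element with $D(T)=\emptyset$.*

*(b) Enumerate $\mathcal S(\sigma)$ as $T_0,T_1,\dots$, compatibly with the order. For $l\geq1$, a simplex $\tau\supset\sigma$ of $\mathbb A_{T_l}$ lies in an earlier apartment if and only if $p(\tau)\subset\{\theta(S)\ge0\}$ for some $S\in D(T_l)$.*

*Proof.* We first prove the following.

**(5.2)** *Let $T$ and $T'$ contain $\sigma$, and let $E'$ be perfect with $T\ge E'$ and $T'\ge E'$. If $\operatorname{Hom}(E',S)\ne0$ for every simple $S\in\mathcal A_T$ off $\sigma$, then $T'\ge T$.*

Otherwise, let $m>0$ be maximal with $H^m_{T'}(T)\ne0$. Take a simple quotient $S'\in\mathcal A_{T'}$ of this module. It is off $\sigma$, since $\operatorname{Hom}(\sigma,T[m])=0$. Also $H_T^{-m}(S')\ne0$.

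Let $m'\ge m$ be maximal with $H^{-m'}_T(S')\ne0$. All composition factors of this module are off $\sigma$, so $E'$ maps nontrivially to its socle. Hence $\operatorname{Hom}(E',S'[-m'])\ne0$. This contradicts $T'\ge E'$ and proves (5.2).

(a) Fix $T\in\mathcal S(\sigma)$ and choose $r$ with $E\ge T[r]$. Any $T'\le T$ in $\mathcal S(\sigma)$ satisfies $T'\ge T[r]$. By Lemma 4.2, it is reached from $T$ in $r$ steps of the form $T''\mapsto(T'')^-_C$, all lying between $T$ and $T'$.

Each intermediate $T''$ satisfies $\sigma\ge T''\ge\sigma$, so it contains $\sigma$. If $\sigma\ne\emptyset$, there are only finitely many choices at each step, because $C$ must have $p(\sigma)$ as a face. If $\sigma=\emptyset$ and $b=0$, there are finitely many by Lemma 3.4(c). This proves finiteness.

A minimal element has $D(T)=\emptyset$. By (5.2), any element with $D(T)=\emptyset$ is the least element.

(b) The condition is sufficient by (5.1). Suppose it fails. Then for each $S\in D(T_l)$ some vertex $P$ of $\tau$ has $[P](S)<0$, so $\operatorname{Hom}(\tau[1],S)\ne0$. Put $E'=E\oplus\tau[1]$. Every $T'\in\mathcal S(\sigma)$ with $\tau\subset\mathbb A_{T'}$ satisfies $T'\ge E'$. Hence $T'\ge T_l$ by (5.2). ∎

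**Corollary 5.2.** *The complex $\Delta_0$ is contractible.*

*Proof.* Take $\sigma=\emptyset$. Each apartment is contractible. For $l\ge1$, the apartment $\mathbb A_{T_l}$ meets the union of the earlier ones in $\bigcup_{S\in D(T_l)}\{\theta(S)\ge0\}$. This set is star-shaped about any point of $C(T_l)$. ∎

### 5.2. The height function

Fix $b\ge1$. For a vertex $P$ of $\Delta_b$, the $R$-module $\operatorname{Hom}(P,E)$ has finite length. Put
$$u(P)=\frac{\dim\big(\operatorname{Hom}(P,E)\otimes_RR/g\big)}{\operatorname{rk}P},$$
and extend $u$ affinely over simplices. The ranks are bounded, because by (F3) there are finitely many alcoves up to translation. So the values of $u$ at vertices lie in $\frac1d\mathbb Z_{\ge0}$ for some integer $d$.

For $T\ge E$ put $\bar M_T=H^0_T(E)\otimes_R R/g$. By (2.3), the restriction of $u$ to $\mathbb A_T\cong\mathbb E$ is the convex function
$$u_T(\theta)=\max\{\theta(L):L\text{ a quotient of }\bar M_T\}.$$

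The zero set of $u$ is $\Delta_{b-1}$. Clearly $u$ vanishes there. Conversely, let $u$ vanish on a simplex $\tau\subset T$, where $T\ge E$. By Nakayama's lemma, all composition factors of $H^0_TE$ are off $\tau$. Choose an alcove $C$ with face $p(\tau)$ on which all simples off $\tau$ are negative. Then $T_C^+$ contains $\tau$, and $T^+_C\ge\Lambda[b-1]$ by (2.4).

**Lemma 5.3.** *Let $T\ge E$ and $\theta\in\mathbb E$.*

*(a) Let $D$ be a set of at most $n$ descents of $T$, with $\theta(S)\le0$ for all $S\in D$. Then there is $\theta'\in\mathbb E$ with $u_T(\theta')\le u_T(\theta)$ and $\theta'(S)=0$ for all $S\in D$.*

*(b) Let $S$ be a descent with $\theta(S)<0$. Then there is $\theta''\in\mathbb E$ with $u_T(\theta'')\le u_T(\theta)$ and $\theta''(S)>0$.*

*Proof.* (a) All coordinates of $\delta$ in the basis of simples are positive. So by Lemma 3.1, the Gram matrix of $D$ is positive definite with nonpositive off-diagonal entries. Its inverse therefore has nonnegative entries. Hence there are $\lambda_S\ge0$ such that $\theta'=\theta+\sum_{S\in D}\lambda_S(S,-)_T$ vanishes on $D$.

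Let $L$ be a quotient of $\bar M_T$ of least length with $\theta'(L)=u_T(\theta')$. For $S\in D$ we have $\operatorname{Hom}(S,L)=0$ by minimality, and $\operatorname{Hom}(L,S)=0$ because $S$ is a descent. So $(S,L)_T\le0$. This gives $u_T(\theta')=\theta'(L)\le\theta(L)\le u_T(\theta)$.

(b) Apply (a) with $D=\{S\}$. Then $\theta'=\theta+\lambda\eta$, where $\eta=(S,-)_T$ and $\lambda>0$. We claim that $\theta''=\theta'+\varepsilon\eta$ works for small $\varepsilon>0$. If not, some quotient $L$ of $\bar M_T$ has $\theta'(L)=u_T(\theta)$ and $\eta(L)>0$.

Let $K\subset L$ be the largest submodule filtered by $S$, and put $L'=L/K$. There are no nonzero maps between $S$ and $L'$, so $\eta(L')\le0$. Hence $K\ne0$. The nonzero space $\operatorname{Hom}(K,S)$ embeds in $\operatorname{Ext}^1(L',S)$, so Lemma 3.1 gives $\eta(L')<0$. Therefore
$$\theta(L')=\theta'(L)-\lambda\eta(L')>u_T(\theta),$$
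which is impossible. ∎

Let $\sigma$ be a nonempty simplex of $\Delta_b$ on which $u$ has constant value $c>0$. Its *descending link* is the full subcomplex of its link in $\Delta_b$ spanned by the vertices with $u<c$.

**Lemma 5.4.** *The descending link of $\sigma$ is nonempty.*

*Proof.* Suppose it is empty. After enlarging $\sigma$, we may assume that $u>c$ at every vertex of its link. Let $T_0$ be the least element of $\mathcal S(\sigma)$, and let $S_1,\dots,S_k$ be its simples off $\sigma$. Then $\operatorname{Hom}(E,S_i)\ne0$ for all $i$. The affine span of $p(\sigma)$ is
$$Z=\{\theta\in\mathbb E:\theta(S_1)=\dots=\theta(S_k)=0\}.$$
Consider the following property of a complex $T\ge E$.

> $(*)$ The function $u_T$ has minimum $c$, and the set $K$ where this is attained has affine span $Z$. For some $x$ in the relative interior $K^\circ$, the objects $S_1,\dots,S_k$ lie in $\mathcal A_T$ and are $(-x)$-stable.

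By convexity, $T_0$ satisfies $(*)$, with $x$ in the relative interior of $p(\sigma)$. We show that $(*)$ is preserved by mutation at a descent. This is a contradiction, because Proposition 4.1 gives a sequence of such mutations after which the minimum is $0$.

Assume $T$ satisfies $(*)$. We first show that the $S_i$ are $(-y)$-stable for *every* $y\in K^\circ$. Consider the submodules $A\subset\bar M_T$ with $y(\bar M_T/A)=c$. This set does not depend on $y\in K^\circ$, since an affine function on $K$ that is maximal at a point of $K^\circ$ is constant. It is closed under sums and intersections. Let $A_-\subset A_+$ be its least and greatest members.

Then $A_+/A_-$ is $(-y)$-semistable, and its subobjects in $\mathcal W_T(-y)$ are exactly the modules $A/A_-$. So its stable factors do not depend on $y$. Their classes are annihilated by $Z$, and hence lie in the span of the $[S_i]$. By Corollary 3.2 applied to $-x$, each factor is one of the $S_i$.

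Let $Z'\supset Z$ be the affine subspace annihilating all these factors. Near $x$, the function $u_T$ is the maximum of the functions $\theta(\bar M_T/A)$, with $A$ as above, and these all agree on $Z'$. So $u_T|_{Z'}$ is affine near its minimum $x$, hence constant near $x$. Thus $Z'=Z$, and every $S_i$ occurs as a factor. This proves that the $S_i$ are $(-y)$-stable.

Now let $S$ be a descent of $T$. It is not one of the $S_i$, since $\operatorname{Hom}(E,S)=0$. If $Z$ annihilated $S$, then $S$ would be $(-x)$-stable with class in the span of the $[S_i]$, contrary to Corollary 3.2. So some point of $K$ is nonzero on $S$. By Lemma 5.3(b), there is then a point $y\in K^\circ$ with $y(S)>0$.

By (5.1), the convex functions $u_{\mu_ST}$ and $u_T$ agree near $y$. So $u_{\mu_ST}$ has minimum $c$, its minimum set spans $Z$, and $y$ lies in the relative interior of that set. Finally, apply Lemma 3.3(b) with $\zeta=-y$ and with $\mathcal F_C$ the extension closure of $S$. It gives $\mathcal W_{\mu_ST}(-y)=\mathcal W_T(-y)$. Thus $\mu_ST$ satisfies $(*)$. ∎

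**Lemma 5.5.** *The descending link of $\sigma$ is contractible.*

*Proof.* Enumerate $\mathcal S(\sigma)$ as in Lemma 5.1, and let $\mathrm{Lk}_l$ be the link of $\sigma$ in $\mathbb A_{T_l}$. These complexes cover the link of $\sigma$ in $\Delta_b$. For a subcomplex $\Xi$, let $\Xi^<$ be its full subcomplex on the vertices with $u<c$.

Let $Z$ be the affine span of $p(\sigma)$, and let $x$ lie in the relative interior of $p(\sigma)$. The cone over $\mathrm{Lk}_l$ is a complete fan in the vector space $\mathbb E/Z$. The directional derivative of $u_{T_l}$ at $x$ is a convex function $f$ on $\mathbb E/Z$. It is linear on each cone and takes the value $u(P)-c$ at each vertex $P$. Also $f(\theta)\le u_{T_l}(\theta)-c$, with equality near $x$.

The set $O=\{f<0\}$ is convex. For any subcomplex $\Xi\subset\mathrm{Lk}_l$, the complex $\Xi^<$ is homotopy equivalent to $O\cap\operatorname{cone}(\Xi)$. To see this, shrink to zero the coordinates of the vertices with $u\ge c$. In particular, $\mathrm{Lk}_l^<$ is empty or contractible.

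Let $l\ge1$. By Lemma 5.1, the intersection of $\mathrm{Lk}_l$ with the union of the earlier links has cone
$$H=\bigcup_{S\in D(T_l)}\{\theta(S)\ge0\}.$$
If $O\subset H$, then $\mathrm{Lk}_l^<$ adds nothing. Otherwise, represent a ray of $O\setminus H$ by a point near $x$ and apply Lemma 5.3(a). This gives a point of $O$ that vanishes on all of $D(T_l)$, and $O\cap H$ is star-shaped about it. In this case a contractible complex is attached along a contractible subcomplex.

So the descending link is homotopy equivalent to $\mathrm{Lk}_0^<$. It is nonempty by Lemma 5.4, hence contractible. ∎

**Proposition 5.6.** *The complex $\Delta$ is contractible.*

*Proof.* Fix $b\ge1$ and a value $c>0$ of $u$ at a vertex. We pass from the full subcomplex of $\Delta_b$ on $\{u<c\}$ to the full subcomplex on $\{u\le c\}$ as follows. For each simplex $\sigma$ on which $u\equiv c$, in order of dimension, attach the join $\sigma*\Xi$ along $\partial\sigma*\Xi$, where $\Xi$ is the descending link of $\sigma$.

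Both joins are contractible by Lemma 5.5. The values of $u$ at vertices are discrete, so $\Delta_{b-1}\subset\Delta_b$ is a homotopy equivalence. Now use Corollary 5.2. ∎

### 5.3. Proof of Theorem B(2) and (3)

The complement $\mathbb C^n\setminus\mathcal H^{\rm aff}_{\mathbb C}$ is homotopy equivalent to its Salvetti complex [Sa]. This complex has one cell for each alcove $C$ and each nonempty face $F$ of $\overline C$. The cell is a copy of the polytope dual to $F$, with edges oriented away from $C$.

By (F2), left mutation defines a connected covering $\mathcal X$ of the Salvetti complex whose vertices are the reachable tilting complexes. Its fundamental group is the stabiliser of the isomorphism class of $\Lambda$.

The cells of $\mathcal X$ are the pairs $(T,D)$, where $D$ is a proper subset of the simples of $\mathcal A_T$. The vertices of $(T,D)$ are the $T_C^-$, where $C$ runs over the alcoves around the face of $C(T)$ cut out by $D$. For these alcoves, all composition factors of objects of $\mathcal F_C$ lie in $D$.

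For a nonempty simplex $\sigma$ of $\Delta$, let $\mathcal X_\sigma$ be the subcomplex of cells all of whose vertices contain $\sigma$. We show that it is contractible.

Take any $b$ with $\sigma\subset\Delta_b$. By (2.2), the cells with all vertices in $\mathcal S(\sigma)$ are the $(T_l,D)$ with $D\subset D(T_l)$. Add them in the order of Lemma 5.1. For $l=0$ we get a point. For $l\ge1$ we attach the positive-dimensional polytope $(T_l,D(T_l))$ along the union of its faces that do not contain the vertex $T_l$. That union is contractible, so the homotopy type does not change. Letting $b\to\infty$ shows that $\mathcal X_\sigma$ is contractible.

The subcomplexes $\mathcal X_P$, for $P$ a vertex of $\Delta$, cover $\mathcal X$. Their nonempty intersections are the $\mathcal X_\sigma$, and their nerve is $\Delta$. By the nerve theorem and Proposition 5.6, $\mathcal X$ is contractible.

Hence the complement is aspherical and the stabiliser of $\Lambda$ is trivial. Since $\mathcal A_T$ determines $T$, the heart $\mathcal A_\Lambda$ also has trivial stabiliser. So the action on $\mathcal D$ is faithful.

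By [HW2, Theorem 1.3], $\operatorname{Stab}^\circ_n\mathcal D$ is the regular covering of the complement whose Galois group is the image of this action. It is therefore the universal cover, and it is contractible. ∎

## 6. Proof of Theorem A

Let $\mathcal D_k\subset D^b(\operatorname{coh}X)$ consist of the complexes supported over $p_k$. Then $\ker j^*=\bigoplus_k\mathcal D_k$.

Let $\mathcal P$ be Van den Bergh's local projective generator for perverse sheaves, a vector bundle on $X$ [VdB]. On the $k$-th formal fibre it corresponds to a progenerator for the algebra $\Lambda_k$. Put
$$\mathcal A=\bigoplus_k\mathcal A_{\Lambda_k}=\{A\in\ker j^*:\operatorname{Hom}(\mathcal P,A[i])=0\text{ for }i\ne0\}.$$
This heart contains $\mathcal O_x$ for every closed point $x$ of a flopping curve.

We use two properties of Namanya's construction [N, Proposition 5.3 and §§7–8].

- The functor $m^{\rm aff}(\gamma_1,\dots,\gamma_t)$ acts on $\mathcal D_k$ by the mutation action of $\gamma_k$.
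- It is Fourier–Mukai and satisfies $j^*\circ m^{\rm aff}(\gamma)\cong j^*$. Indeed, the bimodule defining each generator, or its inverse, differs from the diagonal bimodule by a cone with finite length cohomology at some $p_k$.

**Injectivity** follows from the first property and Theorem B(2).

**The image.** Let $\Phi$ be a Fourier–Mukai autoequivalence with $j^*\Phi\cong j^*$. It preserves $\ker j^*$. It also preserves perfect complexes, since they are the homologically finite objects.

So $\Phi\mathcal A$ is the heart of a bounded t-structure on $\bigoplus_k\mathcal D_k$, and $\mathbf R\!\operatorname{Hom}(\Phi\mathcal P,-)$ is t-exact for it. Let $Q_k\in\operatorname{per}\Lambda_k$ correspond to the pullback of $\Phi\mathcal P$ to the $k$-th formal fibre.

We claim that $Q_k$ is presilting. Let $K$ be the Koszul complex, in degrees $-3,\dots,0$, on a system of parameters at $p_k$. Then $Q_k\otimes K$ lies in $\mathcal D_k$ and has no nonzero maps to $\Phi\mathcal A[i]$ for $i<0$. So it lies in nonpositive degrees for the heart $\Phi\mathcal A$. Therefore $\mathbf R\!\operatorname{Hom}(Q_k,Q_k)\otimes K$ has no positive cohomology. Nakayama's lemma proves the claim.

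By Theorem B(1), a shift of $Q_k$ lies in $\operatorname{add}T_k$ for some reachable $T_k$. Over the punctured spectrum $Q_k$ agrees with $\mathcal P$. So the shift is zero, and every summand of $N$ is a summand of $N_{C(T_k)}$. By (F1), $C(T_k)=C_0$ and $\operatorname{add}Q_k=\operatorname{add}T_k$.

Thus $\Phi\mathcal A=\bigoplus_k\mathcal A_{T_k}$, and each $T_k$ is obtained from $\Lambda_k$ by mutation along a loop. Hence there is $\gamma$ such that $\Psi=m^{\rm aff}(\gamma)\circ\Phi$ preserves $\mathcal A$. It remains to show that $\Psi\cong\mathrm{Id}$.

Choose an ample line bundle $\mathcal L$ on $X_{\rm con}$, and put $\mathcal P_m=\mathcal P\otimes h^*\mathcal L^{-m}$. For every closed point $x$ and every $i\neq0$ we have $\operatorname{Hom}(\Psi\mathcal P_m,\mathcal O_x[i])=0$. On $X^\circ$ this follows from $j^*\Psi\cong j^*$, and on the flopping curves it follows from $\Psi\mathcal A=\mathcal A$. So $\Psi\mathcal P_m$ is a vector bundle.

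The variety $X$ is normal and $X\setminus X^\circ$ has codimension two. Therefore $j^*\Psi\cong j^*$ extends to isomorphisms $\Psi\mathcal P_m\cong\mathcal P_m$ that are compatible with all maps between the $\mathcal P_m$.

An object $A\in\mathcal A$ corresponds to a sheaf of $h_*\mathcal End(\mathcal P)$-modules on $X_{\rm con}$. This sheaf is recovered from the graded module $\bigoplus_m\operatorname{Hom}(\mathcal P_m,A)$. So $\Psi A\cong A$. In particular, $\Psi\mathcal O_x\cong\mathcal O_x$ for $x$ on a flopping curve. For $x\in X^\circ$, the object $\Psi\mathcal O_x$ restricts to $\mathcal O_x$ on $X^\circ$ and is orthogonal to $\ker j^*$. So again $\Psi\mathcal O_x\cong\mathcal O_x$.

A Fourier–Mukai functor fixing all skyscraper sheaves has a kernel that is a sheaf, flat over $X$, with fibres $\mathcal O_x$. This kernel is a line bundle on the diagonal, as in [Hu, Corollary 5.23]. For $\Psi$ the line bundle is trivial on $X^\circ$, hence trivial on $X$. Thus $\Psi\cong\mathrm{Id}$ and $\Phi\cong m^{\rm aff}(\gamma^{-1})$. ∎
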